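\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\on}{\operatorname}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title[The characteristic polynomial of random regular digraphs and graphs]{The characteristic polynomial of random regular digraphs and graphs is irreducible at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

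\begin{abstract}
Choose a $d$-regular digraph, or a $d$-regular graph, uniformly at random on $n$ vertices. We prove that for every degree $d$ between an absolute constant and $n/2$, with probability at least $1-n^{-d^c}$, its characteristic polynomial is $t-d$ times an irreducible polynomial whose Galois group is alternating or symmetric. In particular, the spectrum is simple throughout the range from bounded to linear degree. The proof combines a sharp count of eigenvectors modulo primes much larger than $n$ with the recent zero-free half-plane for Dedekind zeta functions.
\end{abstract}

\maketitle

\section{Introduction}

Write $\mc{M}_{n,d}$ for the set of $n\times n$ zero-one matrices with all row and column sums equal to $d$. These are the adjacency matrices of $d$-regular digraphs, with loops permitted. When $nd$ is even, write $\mc{M}^{\on{sym}}_{n,d}$ for the adjacency matrices of simple $d$-regular graphs. Every such matrix $A$ has the eigenvalue $d$. Its other eigenvalues are the roots of
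\[\chi_A(t)=\frac{\det(tI-A)}{t-d}\in\mb{Z}[t],\]
the characteristic polynomial of $A$ on the space of vectors with sum zero.

The singularity problem asks whether $t$ divides $\chi_A$. It is the first case of a broader question: does the spectrum of a random regular digraph or graph have any algebraic structure that regularity does not force? We show that $\chi_A$ has no proper factor at all, with no restriction on how $d$ grows with $n$.

\begin{theorem}\label{thm:main}
There are absolute constants $c,d_0>0$ with the following property. Let $d_0\le d\le n/2$, and let $A$ be uniformly distributed in $\mc{M}_{n,d}$ or in $\mc{M}^{\on{sym}}_{n,d}$. Then
\[\mb{P}\big[\chi_A\text{ is irreducible over }\mb{Q}\text{ and its Galois group contains }\on{Alt}(n-1)\big]\ge 1-n^{-d^{c}}.\]
\end{theorem}

\begin{remark}
Complementation acts on the roots of $\chi_A$ by $t\mapsto -t$ or $t\mapsto -1-t$, so the conclusion extends to $n/2<d<n-d_0$, with the complementary degree in the bound. The proof uses Liu's zero-free half-plane for Dedekind zeta functions (Theorem~\ref{thm:liu}), which is at present a preprint. That result is a weak form of the extended Riemann hypothesis and enters only in Section~\ref{sec:irreducible}.
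\end{remark}

\begin{corollary}\label{cor:simple}
With the same probability, $A$ has $n$ distinct eigenvalues, and each eigenvalue other than $d$ has degree $n-1$ over $\mb{Q}$. Moreover, the only rational linear relation among the coordinates of a corresponding eigenvector is that they sum to zero. In particular, these coordinates are nonzero and pairwise distinct.
\end{corollary}

Indeed, such an eigenvector can be scaled to have entries in the field generated by its eigenvalue. A rational vector orthogonal to it is then orthogonal to its $n-1$ conjugates, and these span the sum-zero vectors.

Most of the paper is devoted to a statement over finite fields. For a prime $p$ and $\Lambda\in\mb{F}_p^{\ell\times\ell}$, let $N_p(A,\Lambda)$ be the number of $X\in\mb{F}_p^{n\times\ell}$ with linearly independent columns such that $\one^TX=0$ and $AX=X\Lambda$. Put
\begin{equation}\label{eq:omega}
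\gamma=10^{-4},\qquad \omega=d^{\gamma/2}\log n.
\end{equation}

\begin{theorem}\label{thm:modp}
For each $\ell\ge1$ there is $d_0(\ell)$ with the following property. Let $d_0(\ell)\le d\le n/2$, and let $A$ be uniform in $\mc{M}_{n,d}$ or $\mc{M}^{\on{sym}}_{n,d}$. There is an event $\mc{G}$, not depending on $\ell$, with $\mb{P}[\mc{G}]\ge1-e^{-\omega}$, such that
\[\mb{E}\big[1_{\mc{G}}\,N_p(A,\Lambda)\big]\le 1+e^{-\omega}\]
for every prime $n<p\le e^{\omega}$. Here $\Lambda\in\mb{F}_p^{\ell\times\ell}$ is arbitrary in the directed case, and diagonal with distinct diagonal entries in the undirected case.
\end{theorem}

\subsection{Background}
That random regular digraphs are invertible with high probability was proved, in different ranges of $d$, by Cook \cite{Cook}, by Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY}, and by Huang \cite{Huang} and M\'esz\'aros \cite{Mes}. Our starting point is the work of Jain, Sah and Sawhney \cite{JSS}, who obtained the optimal lower tail for the smallest singular value of dense random regular digraphs, and with it an exponential bound on the singularity probability. Song, Wang, Yin and Yu \cite{SWYY} recently treated the singularity problem for dense undirected regular graphs. For fixed $d$, He and Huang \cite{HH} bounded the smallest singular value of fixed shifts of $A$ and deduced the oriented Kesten--McKay law.

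These invertibility results exclude one prescribed eigenvalue at a time. Statements about all eigenvalues at once are mostly known for independent entries. Tao and Vu \cite{TV} proved Babai's conjecture that $G(n,1/2)$ has simple spectrum, and Luh and Vu \cite{LV} extended this to sparser random graphs. For regular graphs of fixed degree, bulk universality is now known \cite{HHW}, but local statistics alone do not exclude a few repeated eigenvalues.

The closest results to Theorem~\ref{thm:main} are due to Eberhard \cite{Eb} for matrices with independent entries, and to Ferber, Jain, Sah and Sawhney \cite{FJSS} for symmetric sign matrices. They prove irreducibility of the characteristic polynomial under the extended Riemann hypothesis (and, in \cite{Eb}, unconditionally for special entry distributions). The conditional proofs use the method of Breuillard and Varj\'u \cite{BV}, as we do. That method needs only a zero-free half-plane. Such a half-plane was established for Dirichlet $L$-functions by OpenAI \cite{OAI}, and for all Dedekind zeta functions by Liu \cite{Liu}.

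Theorem~\ref{thm:modp} is closest to the work of Huang \cite{Huang} and M\'esz\'aros \cite{Mes}, who introduced the first moment method over finite fields for random regular graphs. They take $d$ fixed, and sort vectors by how often each element of $\mb{F}_p$ occurs as a coordinate. This requires $p$ to be much smaller than $n$, whereas irreducibility needs $p$ to be at least a large power of $n$. The models they use are also no longer contiguous to the uniform one when $d$ grows.

\subsection{Overview of the proof}
By the prime ideal theorem, the number of Galois orbits on $\ell$-tuples of distinct roots of a squarefree integer polynomial equals the average, over primes $p$, of the number of $\ell$-tuples of distinct roots in $\mb{F}_p$. Given a zero-free half-plane, primes of size $n^{C}$ suffice. Theorem~\ref{thm:modp} bounds the expected number of such tuples by $1+o(1)$, so there is usually a single orbit. We now describe the proof of Theorem~\ref{thm:modp}.

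\smallskip\noindent\textbf{Vectors and frequencies together.}
We expand the condition $AX=X\Lambda$ in additive characters, and regard $X$ and the frequency as a single labelling of the vertices. The phase is then a sum of values of a bilinear form over the edges. Labellings whose differences are exactly orthogonal give the main term. All others are bounded in absolute value.

\smallskip\noindent\textbf{Blocks.}
We bound each Fourier coefficient by a product over bipartite blocks. For small $d$, the blocks are large matchings inside the graph that can be rerandomized independently without leaving the uniform model. Splitting the matrix so as to obtain many independent switchings is in the spirit of \cite{JSS}. For large $d$, the blocks come from a comparison with the binomial random graph.

\smallskip\noindent\textbf{A single block.}
Two estimates control one block. The first is a large deviation bound for the corank of a signed sum of permutation matrices, uniform in $p$ (Lemma~\ref{lem:corank}). The second says that two nearly orthogonal sequences usually lie in cosets of orthogonal subspaces, apart from a few terms (Lemma~\ref{lem:flat}). Its proof adapts the comparison with a lazier random matrix due to Kahn, Koml\'os and Szemer\'edi \cite{KKS}.

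\smallskip\noindent\textbf{From blocks to the whole graph.}
Finner's inequality and a dimension count force the subspaces attached to different blocks to agree (Proposition~\ref{prop:global}). The labellings that remain are handled by Cauchy--Schwarz and an anti-concentration bound for a single vector.

\subsection{Extensions}
Three questions are left open. First, we do not treat $3\le d<d_0$. When $d$ is small, there are far fewer regular graphs than vectors in $\mb{F}_p^n$ for the primes we need, and we do not see how to apply our method. Second, we do not decide between the alternating and symmetric groups. Third, we have not optimized the failure probability. For the singularity of dense digraphs it is weaker than the exponential bound of \cite{JSS}.

\subsection{Notation}
We treat both models as a uniformly random $d$-regular spanning subgraph $G$ of a \emph{host} graph. In the directed case the host is $K_{n,n}$, with sides $\mc{L}$ (rows) and $\mc{R}$ (columns). In the undirected case it is $K_n$, and $\mc{L}=\mc{R}=[n]$. The host has $N\in\{2n,n\}$ vertices.

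We write $\|t\|$ for the distance from $t$ to the nearest integer, $e(t)=e^{2\pi it}$, and $e_p(t)=e(t/p)$. Constants $C,c>0$ may change from line to line, and may depend on $\ell$ or on the dimension $h$ introduced below. We always assume that $d$, and hence $n$, is sufficiently large in terms of $\ell$.

\subsection{Organization}
Section~\ref{sec:prelim} proves the estimates for a single vector and a single block. Section~\ref{sec:blocks} constructs the blocks and combines them. Sections~\ref{sec:modp} and~\ref{sec:irreducible} prove Theorems~\ref{thm:modp} and~\ref{thm:main}, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{Two switching lemmas}
Both lemmas in this subsection are standard.

\begin{lemma}[Balancing degrees]\label{lem:balance}
Consider the subgraphs of a complete or complete bipartite graph with prescribed degrees. Suppose that $d_u\ge d_v+2$, with $u,v$ on the same side in the bipartite case. Then replacing $(d_u,d_v)$ by $(d_u-1,d_v+1)$ does not decrease the number of subgraphs.
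\end{lemma}

\begin{proof}
Fix the set of vertices other than $u,v$ that are adjacent to exactly one of $u,v$, and fix all edges not joining this set to $\{u,v\}$. If the set has $m$ elements, of which $a$ must be joined to $u$, then $2a-m=d_u-d_v\ge2$. Hence $\binom{m}{a-1}\ge\binom ma$.
\end{proof}

\begin{lemma}[Edge exposure]\label{lem:expose}
Let $d\le n/100$. Reveal the edges of $G$ one at a time. At each step choose a vertex $u$ with an unrevealed edge, as a function of the past, and reveal a uniformly random unrevealed edge at $u$. In each of the first $nd/10$ steps, conditionally on the past, the other endpoint equals any given vertex with probability at most $2/n$.
\end{lemma}

\begin{proof}
Given the past, $G$ is uniform among the graphs containing the revealed set $F$. Suppose that $u$ has $r$ unrevealed edges and that $uv\notin F$. If $uv\in G$, choose an oriented edge $ab\in G\setminus F$ (with $a$ on the side of $v$, in the bipartite case) such that $a$ is neither equal nor adjacent to $u$, and $b$ is neither equal nor adjacent to $v$. There are at least $nd-2|F|-2d(d+1)\ge nd/2$ choices. Replace $uv,ab$ by $ua,vb$. Each resulting graph arises in at most $rd$ ways. Thus $uv\in G$ has conditional probability at most $2r/n$, and this edge is then revealed with probability $1/r$.
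\end{proof}

\subsection{Anti-concentration for a single vector}
For a function $x$ from $\mc{R}$ to an abelian group and $v\in\mc{L}$, let $(Gx)_v$ be the sum of $x_u$ over the neighbors $u$ of $v$.

\begin{lemma}[Single vector bound]\label{lem:single}
Suppose that exactly $s\ge1$ vertices lie outside a largest level set of $x$. Then, for every $y$:
\begin{enumerate}[(a)]
\item $\mb{P}[Gx=y]\le\exp(-c\min(sd,n))$;
\item if $sd\le n/100$, then $\mb{P}[Gx=y]\le(96sd/n)^{sd/4}$.
\end{enumerate}
The same holds with the roles of $\mc{L}$ and $\mc{R}$ exchanged.
\end{lemma}

\begin{proof}
(a) For any $t\le\lceil s/2\rceil$ there are $t$ disjoint pairs $(u_i,v_i)$ with $x_{u_i}\ne x_{v_i}$. Let $U$ be their union. Call a vertex outside $U$ \emph{private} if it has exactly one neighbor in $U$, and let $a_i,b_i$ be the numbers of private neighbors of $u_i,v_i$. Condition on everything except how the $a_i+b_i$ private neighbors of each pair are divided between its two members. All divisions are equally likely, and they give distinct values of $Gx$. Since $\binom{a+b}{a}\ge2^{\min(a,b)}$,
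\begin{equation}\label{eq:private}
\mb{P}[Gx=y]\le\mb{E}\,2^{-\sum_i\min(a_i,b_i)}.
\end{equation}

Let $\eps$ be a small absolute constant. If $d\le\eps n$, take $t=\min(\lceil s/2\rceil,\lfloor\eps n/d\rfloor)$ and expose the edges at $U$. Call a step a \emph{collision} if its endpoint is in $U$ or has been reached before. By Lemma~\ref{lem:expose}, this has conditional probability at most $8\eps$. So there are more than $td/4$ collisions with probability at most $2^{2td}(8\eps)^{td/4}\le e^{-td}$. Otherwise, all but $td/2$ of the $2td$ edge-ends at $U$ lead to private vertices, and
\[\sum_i\min(a_i,b_i)\ge\sum_i(a_i+b_i-d)\ge td/2.\]
As $td\ge\min(sd,\eps n)/2$, the claim follows from \eqref{eq:private}.

If $d>\eps n$, take $t=1$, so that $a_1=b_1$. Condition on whether $u_1v_1$ is an edge. The neighborhoods of $u_1,v_1$ outside $U$ are then $d'$-subsets of a set of size $n'$, where $d'\in\{d-1,d\}$ and $n'\in\{n-2,n\}$. There are $\binom{n'}{d'}\binom{d'}{j}\binom{n'-d'}{j}$ such pairs of subsets with $a_1=j$. By Lemma~\ref{lem:balance}, applied to the graph on the other vertices, the probability of an individual pair is nondecreasing in $j$. Comparing with $j_0=\lfloor\eps n/4\rfloor$ gives
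\[\mb{P}[a_1\le\eps'n]\le2^{-j_0}\sum_{j\le\eps'n}\binom nj^2\le e^{-cn}\]
when $\eps'$ is sufficiently small in terms of $\eps$. Now apply \eqref{eq:private}.

(b) Subtracting a constant from $x$ only translates $y$, so assume that the support $U$ of $x$ has size $s$. We may assume that the support $Y$ of $y$ has size at most $sd$. Expose the edges at $U$, which takes between $sd/2$ and $sd$ steps. If $Gx=y$, then no vertex outside $U\cup Y$ is reached exactly once. Hence at least $sd/4$ steps end in $U\cup Y$ or at a vertex reached before. Each step does so with conditional probability at most $6sd/n$, giving the bound $2^{sd}(6sd/n)^{sd/4}$.
\end{proof}

\subsection{The corank of a sum of permutation matrices}
The point of the next lemma is that each unit of corank costs a power of $m$ that grows with the number of summands.

\begin{lemma}[Large corank is unlikely]\label{lem:corank}
Let $m$ be sufficiently large and $2\le k\le m^{1/100}$. Let $M=\pm\Pi_1\pm\dots\pm\Pi_k$, where the signs are fixed and the $\Pi_j$ are independent uniform $m\times m$ permutation matrices. For every prime $p$ and every integer $r\ge m^{29/30}$,
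\[\mb{P}[\on{corank}_{\mb{F}_p}M\ge r]\le m^{-kr/10}.\]
\end{lemma}

\begin{proof}
Assume $r\le m$, and put $J=\lceil2m/r\rceil\le3m^{1/30}$. Call a set of coordinates \emph{independent} for a subspace if the projection of the subspace to these coordinates is onto.

Suppose that $\dim\ker M\ge r$. For $F\subseteq[m]$, let $\on{rk}(F)$ be the dimension of the projection of $\ker M$ to $F$. Choose $F$ to maximize $|F|-J\on{rk}(F)$. Comparison with the empty set gives $\on{rk}(F)\le r/2$. Let $U=[m]\setminus F$, and let $\mc{K}\subseteq\mb{F}_p^U$ be the kernel of the submatrix formed by the columns in $U$. Then $\dim\mc{K}\ge r/2$. By maximality, the projection of $\mc{K}$ to any $X\subseteq U$ has dimension
\[\on{rk}(F\cup X)-\on{rk}(F)\ge|X|/J.\]
By Edmonds' matroid partition theorem \cite{Ed}, this implies that $U$ can be partitioned into $J$ independent sets. Let $W$ index a basis among the rows of the submatrix. We have found $U,W\subseteq[m]$ with $|U|-|W|\ge r/2$ such that, for $\mc{K}=\ker M[W,U]$:
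\begin{enumerate}[(i)]
\item $U$ is a disjoint union of $J$ sets that are independent for $\mc{K}$;
\item every row outside $W$, restricted to $U$, annihilates $\mc{K}$.
\end{enumerate}

Fix $U,W$, of sizes $u,w$ with $u-w\ge r/2$. Let $\pi_j$ be the bijection from rows to columns given by $\Pi_j$. Put $Y_j=\pi_j^{-1}(U)\setminus W$ and $y_j=|Y_j|\ge u-w$. Condition on the sets $Y_j$ and on the restrictions of the $\pi_j$ to $W$. This determines $\mc{K}$, and we assume (i). The restrictions $\pi_j|_{Y_j}$ are independent uniform bijections onto known subsets of $U$.

Let $x$ be uniform in $\mc{K}$, and let $\sigma(x)=\sum_{a\in U}e_p(x_a)$. By (i), $\sigma$ is a sum of $J$ terms, each of which is a sum of at most $m$ independent centered variables of modulus one. Hoeffding's inequality gives $(\mb{E}|\sigma|^k)^{1/k}\le Z:=CJ\sqrt{km}$. By orthogonality of characters, for $1\le i\le k$ and fixed signs, the number of $(a_1,\dots,a_i)\in U^i$ such that $\pm x_{a_1}\pm\dots\pm x_{a_i}$ vanishes on $\mc{K}$ is at most $\mb{E}|\sigma|^i\le Z^i$. Applying this to each row outside $W$, we see that (ii) has conditional probability at most
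\[\prod_{j=1}^k\frac{Z^{y_j}}{y_j!}\le\prod_{j=1}^k\Big(\frac{eZ}{y_j}\Big)^{y_j}\le\prod_{j=1}^km^{-0.4y_j}.\]

It remains to pay for the choice of $U$ and $W$. For $y\ge u-w$,
\[\mb{P}[y_j=y]=\frac{\binom{w}{y-u+w}\binom{m-w}{y}}{\binom mu}=\frac{\binom uy\binom{m-u}{y-u+w}}{\binom mw}.\]
Both numerators are at most $(em/y)^{2y}\le m^{0.1y}$. Use the first expression for $j=1$, the second for $j=2$, and the trivial bound for $j>2$. The two denominators cancel the number of pairs $(U,W)$ of the given sizes. The total probability is therefore at most
\[(m+1)^2\Big(\sum_{y\ge r/2}m^{-0.3y}\Big)^k\le m^{-kr/10}.\qedhere\]
\end{proof}

\subsection{Nearly orthogonal sequences}
Let $p$ be odd, and let $E=\mb{F}_p^h$ carry a nondegenerate symmetric bilinear form $\beta$. Orthogonal complements refer to $\beta$. Note that $E$ has at most $p^{h^2}$ subspaces.

\begin{definition}
For $u,w\in E^m$, define
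\[\theta(u,w)=\frac1{m^4}\sum_{a,a',b,b'}\Big\|\frac{\beta(u_a-u_{a'},w_b-w_{b'})}{p}\Big\|^2,\qquad
\varphi(u,w)=\mb{E}_\pi\,e_p\Big(\sum_a\beta(u_a,w_{\pi(a)})\Big),\]
where $\pi$ is a uniform permutation of $[m]$. We call $(u,w)$ \emph{$s$-flat} if, for some subspace $V$, all but at most $s$ of the $u_a$ lie in one coset of $V$, and all but at most $s$ of the $w_b$ lie in one coset of $V^\perp$.
\end{definition}

\begin{lemma}[Decay of $\varphi$]\label{lem:phi}
For $m\ge2$ we have $|\varphi(u,w)|\le2\exp(-c\,\theta(u,w)^2m)$.
\end{lemma}

\begin{proof}
Let $\sigma,\tau$ be independent uniform permutations. Match $\sigma(i)$ to $\tau(i)$, after exchanging each pair $\tau(2i-1),\tau(2i)$ independently with probability $1/2$. The resulting bijection is uniform. Put
\[t_i=\beta(u_{\sigma(2i-1)}-u_{\sigma(2i)},w_{\tau(2i-1)}-w_{\tau(2i)})/p,\qquad Y=\sum_{i\le m/2}\|t_i\|^2.\]
Averaging over the exchanges gives $|\varphi|\le\mb{E}\prod_i|\cos\pi t_i|\le\mb{E}e^{-2Y}$. We have $\mb{E}Y\ge\theta m/3$, and a transposition of $\sigma$ or $\tau$ changes $Y$ by at most $1/2$. Azuma's inequality gives $\mb{P}[Y\le\theta m/6]\le\exp(-c\theta^2m)$, and the lemma follows.
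\end{proof}

There are $p^{hm}$ pairs in $V^m\times(V^\perp)^m$. We next show that far fewer pairs are nearly orthogonal for any other reason.

\begin{lemma}[Nearly orthogonal pairs are usually flat]\label{lem:flat}
There is $K=K(h)$ such that, if $p\ge K$ and $K\log^2p\le D\le m$, then at most $2^{-m}p^{hm}$ pairs $(u,w)$ have $\theta(u,w)\le1/D$ and are not $(Km/D)$-flat.
\end{lemma}

\begin{proof}
If $\theta(u,w)\le1/D$, then after subtracting a suitable $u_{a'}$ from $u$ and a suitable $w_{b'}$ from $w$, we have
\begin{equation}\label{eq:homog}
\sum_{a,b}\|\beta(u_a,w_b)/p\|^2\le m^2/D.
\end{equation}
Translations preserve flatness, and there are $p^{2h}\le2^m$ of them. So it suffices to show that at most $3\cdot10^{-m}p^{hm}$ pairs satisfy \eqref{eq:homog} and are not $(Km/D)$-flat.

Let $\eps=1/(12h)$, let $J$ be an integer that is large in terms of $h$, and take $K$ large in terms of $J$. Put $D'=\eps D/J^2$ and
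\[f_w(t)=\frac1m\sum_b\|\beta(t,w_b)/p\|^2,\qquad R(w)=\sum_{t\in E}e^{-D'f_w(t)}.\]

\smallskip\noindent\textbf{A crude bound.}
Let $\nu=D'/(40m)$. Then $e^{-D'\|x\|^2/m}\le1-\nu+\nu\cos2\pi x$ for all real $x$. Let $M$ be an $m\times m$ matrix with independent entries, equal to $0$ with probability $1-\nu$ and to $\pm1$ with probability $\nu/2$ each. By orthogonality of characters,
\[\sum_wR(w)^m\le\sum_{u,w}\mb{E}\,e_p\Big(\sum_{a,b}M_{ab}\beta(u_a,w_b)\Big)=p^{hm}\,\mb{E}\,p^{h\on{corank}M}.\]
A row of $M$ lies in a fixed subspace of codimension at least $r$ with probability at most $(1-\nu)^r$, since $r$ of its entries are then determined by the others (an observation of Odlyzko; see \cite{KKS}). If $\on{corank}M\ge r$, then some $r$ rows lie in the span of the rest. Hence $\mb{P}[\on{corank}M\ge r]\le2^me^{-\nu r^2}$. Since $hr\log p-\nu r^2\le10h^2m\log^2p/D'\le m$, we obtain
\begin{equation}\label{eq:crude}
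\sum_wR(w)^m\le(m+1)(2e)^mp^{hm}\le11^mp^{hm}.
\end{equation}

\smallskip\noindent\textbf{A subspace attached to $w$.}
Let $Z=Z(w)=\{t:f_w(t)\le1/(\eps D)\}$, which contains $0$. Since $\sqrt{f_w}$ is subadditive, $f_w\le1/D'$ on the $J$-fold sumset $JZ$. Thus $|JZ|\le eR(w)$. Let $V_0\subseteq JZ$ be the stabilizer of $JZ$, which is a subspace. Kneser's theorem (see \cite[Chapter~4]{Nat}) states that
\[|JZ|\ge J|Z+V_0|-(J-1)|V_0|.\]
If $Z\subseteq V_0$, set $V(w)=V_0$. Otherwise $|Z+V_0|\ge2|V_0|$, so $|JZ|\ge J|Z|/2$, and we set $V(w)=\{0\}$. In both cases,
\begin{equation}\label{eq:kneser}
|Z\setminus V(w)|\le6R(w)/J,\qquad f_w\le1/D'\text{ on }V(w).
\end{equation}
If $w_b\notin V(w)^\perp$, the average of $\|\beta(t,w_b)/p\|^2$ over $t\in V(w)$ is at least $1/20$. So at most $20m/D'\le\eps m$ of the $w_b$ lie outside $V(w)^\perp$. Define $V(u)$ in the same way.

\smallskip\noindent\textbf{Counting.}
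If \eqref{eq:homog} holds, then $\sum_af_w(u_a)\le m/D$. Hence $\prod_ae^{-D'f_w(u_a)}\ge e^{-m}$, and at most $\eps m$ of the $u_a$ lie outside $Z(w)$. If at least $2\eps m$ of them lie outside $V(w)$, then at least $\eps m$ lie in $Z(w)\setminus V(w)$. By \eqref{eq:crude} and \eqref{eq:kneser}, the number of such pairs is at most
\[e^m\sum_w2^m(6/J)^{\eps m}R(w)^m\le10^{-m}p^{hm}.\]
The same bound holds for pairs with at least $2\eps m$ of the $w_b$ outside $V(u)$.

Consider any remaining pair. If $V(u)^\perp=V(w)$, then it is $(20m/D')$-flat, and hence $(Km/D)$-flat. Otherwise let $U_1=V(w)\cap V(u)^\perp$ and $U_2=V(u)\cap V(w)^\perp$. The space $U_2^\perp=V(u)^\perp+V(w)$ strictly contains $U_1$, so $\dim U_1+\dim U_2\le h-1$. All but $3\eps m$ of the $u_a$ lie in $U_1$, and all but $3\eps m$ of the $w_b$ lie in $U_2$. The number of such pairs is at most
\[p^{2h^2}4^mp^{(h-1)m+6\eps hm}=p^{2h^2}4^mp^{hm-m/2}\le10^{-m}p^{hm}.\qedhere\]
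\end{proof}

\section{Rerandomization, Blocks, and Polarizations}\label{sec:blocks}

\subsection{Labellings}
Fix $\ell$ and a prime $n<p\le e^\omega$. Let $X,\Xi\in\mb{F}_p^{n\times\ell}$ have rows $x_i,\xi_i$. We encode $(X,\Xi)$ as a \emph{labelling} $z$ of the vertices of the host by elements of $E=\mb{F}_p^h$.
\begin{itemize}
\item In the directed case, $h=\ell$ and $\beta$ is the dot product. Row $i$ has label $\xi_i$, and column $j$ has label $x_j$.
\item In the undirected case, $h=2\ell$ and $\beta((x,\xi),(x',\xi'))=x\cdot\xi'+\xi\cdot x'$. Vertex $i$ has label $(x_i,\xi_i)$.
\end{itemize}
In both cases $hN=2\ell n$, and
\[\on{tr}(\Xi^TAX)=\Phi_G(z):=\sum_{uv\in G}\beta(z_u,z_v).\]

We say that $d$ is \emph{small} if $d\le(\log n)^{2/\gamma}$, and \emph{large} otherwise. Set
\[(Q,q,k)=\begin{cases}(n^\gamma,\ \lfloor n^{1/10}\rfloor,\ d)&\text{if $d$ is small},\\
(d^\gamma,\ 4,\ 4)&\text{if $d$ is large, in the directed case},\\
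(d^\gamma,\ 4,\ 3)&\text{if $d$ is large, in the undirected case}.\end{cases}\]
In all cases $Q$ is as large as we wish, and
\begin{equation}\label{eq:params}
\log n\le\log p\le\omega\le Q,\qquad k\le Q,\qquad Q\le n^{\gamma},\qquad 4\le q\le n^{1/10}.
\end{equation}
In particular $q^2\omega\le Q^{-100}n$. We use these inequalities without further mention.

Fix a partition of each of $\mc{L}$ and $\mc{R}$ into $q$ \emph{parts} $P_i$, of sizes $\lfloor n/q\rfloor$ or $\lceil n/q\rceil$. In the undirected case this is a single partition of $[n]$. Two distinct parts are \emph{adjacent} if the host joins them, so the parts form a copy of $K_{q,q}$ or $K_q$.

\begin{definition}[Polarizations]
A \emph{polarization} assigns a subspace $V_v\subseteq E$ to each vertex, so that for some $V$ we have $V_v=V$ on $\mc{L}$ and $V_v=V^\perp$ on $\mc{R}$. In the undirected case this forces $V=V^\perp$. Thus $\sum_v\dim V_v=\ell n$. The \emph{reduction} of $z$ is $\bar z=(z_v\bmod V_v)_v$.

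We call $z$ \emph{degenerate} if $\beta(z_a-z_{a'},z_b-z_{b'})=0$ for all $a,a'\in\mc{L}$ and $b,b'\in\mc{R}$. We call $z$ \emph{almost degenerate} if, for some polarization, $\bar z$ can be made constant on each part by changing at most $Q^{-6}n$ coordinates in total.
\end{definition}

The aim of this section is the following estimate.

\begin{proposition}\label{prop:minor}
There is an event $\mc{G}$, not depending on $p$ or $\ell$, with $\mb{P}[\mc{G}]\ge1-e^{-\omega}$, such that $\Psi(z)=\mb{E}[1_{\mc{G}}\,e_p(\Phi_G(z))]$ satisfies
\[\sum_{z\text{ not almost degenerate}}|\Psi(z)|\le p^{\ell n}e^{-2\omega}.\]
\end{proposition}

\subsection{From blocks to the whole graph}

\begin{definition}[Block system]
A \emph{block system} is a family of sets $S_{ij}\subseteq P_i$, called \emph{halves}, indexed by ordered pairs of adjacent parts, such that $|S_{ij}|=|S_{ji}|$ and:
\begin{enumerate}[(B1)]
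\item every vertex lies in at most $k$ halves, and all but at most $Q^{-90}n$ vertices lie in exactly $k$;
\item $|S_{ij}|\le2kn/q^2$, and $|S_{ij}\cap S_{ij'}|\ge n/(4q^3)$ for all distinct $j,j'$ adjacent to $i$.
\end{enumerate}
The \emph{blocks} are the pairs $B=(S_{ij},S_{ji})$ with $i<j$. Such a block has size $b_B=|S_{ij}|\ge n^{0.6}$. We write $z_B\in E^{b_B}\times E^{b_B}$ for the restriction of $z$ to its two halves.
\end{definition}

\begin{definition}[Admissible weight]
A function $g\colon E^b\times E^b\to[0,1]$ is \emph{admissible} if
\begin{enumerate}[({A}1)]
\item the sum of $g^k$ over all pairs is at most $p^{hb}\exp(Q^{-80}b)$;
\item the sum of $g^k$ over pairs that are not $(Q^{-20}b)$-flat is at most $p^{hb}\exp(-Q^{-50}b)$.
\end{enumerate}
\end{definition}

\begin{proposition}[Local to global]\label{prop:global}
For every block system and all admissible weights $g_B$,
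\[\sum_{z\text{ not almost degenerate}}\ \prod_Bg_B(z_B)\le p^{\ell n}\exp(-Q^{-73}n).\]
\end{proposition}

\begin{proof}
Given $z$, call $B$ flat if $z_B$ is $(Q^{-20}b_B)$-flat. By (B1),
\begin{equation}\label{eq:cover}
\frac{N-Q^{-90}n}{2}\le\frac1k\sum_Bb_B\le\frac N2\le n.
\end{equation}

\smallskip\noindent\textbf{Many blocks are not flat.}
Suppose that the non-flat blocks have total size at least $Q^{-20}n$. Fix the set of these blocks, in one of at most $2^{q^2}$ ways. For each block in the set, let $F_B$ be $g_B$ times the indicator that $B$ is not flat. For the other blocks let $F_B=g_B$. Each vertex lies in at most $k$ blocks, so Finner's inequality \cite{Fin} states that
\[\mb{E}_z\prod_BF_B(z_B)\le\prod_B\big(\mb{E}_zF_B(z_B)^k\big)^{1/k}\]
for uniform $z$. By (A1), (A2) and \eqref{eq:cover}, these labellings contribute at most
\[2^{q^2}p^{\ell n+hQ^{-90}n}\exp\big(Q^{-80}n-Q^{-70}n/k\big)\le p^{\ell n}\exp(-Q^{-72}n).\]

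\smallskip\noindent\textbf{Assigning cosets.}
For the other labellings we use $g_B\le1$ and simply count. To the halves of each flat block assign cosets $C_{ij},C_{ji}$ that witness its flatness. To the halves of a non-flat block assign $E$ and $\{0\}$. In every block, the directions of the two cosets are orthogonal complements.

Call a vertex $v$ \emph{obedient} if it lies in exactly $k$ halves and $z_v$ belongs to all $k$ corresponding cosets. The number of other vertices is at most
\[Q^{-90}n+2Q^{-20}n+2Q^{-20}kn\le Q^{-18}n.\]
Call $v$ \emph{split} if the cosets of the halves containing $v$ are not all equal.

\smallskip\noindent\textbf{Many vertices are split.}
Suppose that at least $Q^{-10}n$ obedient vertices are split. There are at most $\exp(CQ^{-17}n)$ ways to choose the cosets, the disobedient vertices, and their labels. The label of an obedient vertex lies in the intersection of its $k$ cosets, whose dimension is at most the average of their dimensions. If the vertex is split, the dimension is smaller than this average by at least $1/k$. Indeed, either the $k$ dimensions are not all equal, or two different cosets have the same dimension.

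By \eqref{eq:cover}, these averages sum to at most $hN/2=\ell n$. So the number of such labellings is at most
\[\exp(CQ^{-17}n)\,p^{\ell n-Q^{-10}n/k}\le p^{\ell n}\exp(-Q^{-12}n).\]

\smallskip\noindent\textbf{Few vertices are split.}
In the remaining case at most $2Q^{-10}n$ vertices are split. We finish by showing that $z$ is almost degenerate.

If $C_{ij}\ne C_{ij'}$, then every vertex of $S_{ij}\cap S_{ij'}$ is split. A vertex lies in at most $k^2$ such intersections. By (B2), at most $8Q^{-8}q^3$ triples $(i,j,j')$ have $C_{ij}\ne C_{ij'}$. Let $C_i$ be the most common value of $C_{ij}$ as $j$ varies, and let $t_i$ be the number of $j$ with $C_{ij}\ne C_i$. For each $j$ there are at least $t_i$ indices $j'$ with $C_{ij'}\ne C_{ij}$. Since each part has at least $q/2$ neighbors,
\begin{equation}\label{eq:popular}
\sum_it_i\le16Q^{-8}q^2.
\end{equation}

Call an adjacent pair $\{i,j\}$ \emph{good} if $C_{ij}=C_i$ and $C_{ji}=C_j$. The directions of $C_i$ and $C_j$ are then orthogonal complements. Call a part \emph{typical} if it lies in at most $q/10$ adjacent pairs that are not good. By \eqref{eq:popular}, at most $320Q^{-8}q$ parts are atypical. Any two typical parts in $\mc{L}$ form good pairs with a common third part, so their cosets have the same direction. The same holds in $\mc{R}$. Moreover, some good pair consists of two typical parts. Therefore the directions of the cosets $C_i$ of the typical parts come from a single polarization.

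If $v\in P_i$ and $z_v\notin C_i$, then $v$ is disobedient or lies in a half with $C_{ij}\ne C_i$. By (B2) and \eqref{eq:popular}, there are at most $Q^{-18}n+32Q^{-7}n$ such vertices. The atypical parts contain at most $640Q^{-8}n$ vertices. The total is less than $Q^{-6}n$, so $z$ is almost degenerate.
\end{proof}

\subsection{Small degrees}

\begin{proof}[Proof of Proposition~\ref{prop:minor} for small $d$]
For adjacent parts, call an edge of the bipartite graph $G[P_i,P_j]$ \emph{isolated} if it meets no other edge of $G[P_i,P_j]$. Let $S_{ij}\subseteq P_i$ and $S_{ji}\subseteq P_j$ be the sets of endpoints of the isolated edges. Let $\mc{G}$ be the event that these sets form a block system.

\smallskip\noindent\textbf{The event $\mc{G}$ is likely.}
Every vertex lies in at most $d=k$ halves. For the other conditions we work in the configuration model. A given vertex lies in fewer than $d$ halves with probability $O(d^2/q)$, so the expected number of such vertices is at most $n^{0.91}$. Exposing the neighborhood of radius two of a vertex in $P_i$ also gives
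\[\mb{E}|S_{ij}|=(1+o(1))\frac{dn}{q^2},\qquad\mb{E}|S_{ij}\cap S_{ij'}|=(1+o(1))\frac{d(d-1)n}{q^3}.\]
A switching of two pairs changes each of these counts by $O(d)$. By Azuma's inequality (see \cite[Theorem~2.19]{Wor}), each count is within $n^{0.6}$ of its mean, except with probability $2\exp(-cn^{0.2}/d^3)$. Recall that $n/q^3\ge n^{0.7}$. The configuration is simple with probability at least $e^{-Cd^2}$ \cite{McK1,McK2}, and is then uniform. Hence $\mb{P}[\mc{G}^c]\le\exp(-n^{1/6})\le e^{-\omega}$.

\smallskip\noindent\textbf{Rerandomization.}
Condition on the sets $S_{ij}$ and on all edges of $G$ other than the isolated ones. This determines whether $\mc{G}$ holds. Every choice of perfect matchings between the two halves of each block gives a simple $d$-regular graph with the same conditioned data. So these matchings are independent and uniform, and
\begin{equation}\label{eq:product}
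|\Psi(z)|\le\mb{E}\Big[1_{\mc{G}}\prod_B|\varphi(z_B)|\Big].
\end{equation}
Almost degeneracy depends only on the fixed partition. By Proposition~\ref{prop:global}, it therefore suffices to show that $|\varphi|$ is admissible for $n^{0.6}\le b\le n$.

\smallskip\noindent\textbf{Admissibility.}
Let $k'=2\lfloor d/4\rfloor$, and let $M=\sum_{j\le k'}(-1)^j\Pi_j$ with independent uniform $b\times b$ permutation matrices $\Pi_j$. Then
\[\sum_{u,w}|\varphi(u,w)|^{k'}=\sum_{u,w}\mb{E}\,e_p\Big(\sum_{a,a'}M_{aa'}\beta(u_a,w_{a'})\Big)=p^{hb}\,\mb{E}\,p^{h\on{corank}M}.\]
By \eqref{eq:omega}, we have $p^h\le b^{k'/20}$. Also $b^{1/30}\ge Q^{200}$. Lemma~\ref{lem:corank} gives
\begin{equation}\label{eq:moment}
\sum_{u,w}|\varphi(u,w)|^{k'}\le p^{hb}\big(p^{hb^{29/30}}+1\big)\le p^{hb}\exp(Q^{-80}b).
\end{equation}
Since $k'<k$, this proves (A1).

If $\theta(u,w)>Q^{-21}$, then $|\varphi(u,w)|\le\exp(-Q^{-43}b)$ by Lemma~\ref{lem:phi}. By \eqref{eq:moment}, these pairs contribute at most $p^{hb}\exp(-Q^{-44}b)$ to the sum of $|\varphi|^k$. By Lemma~\ref{lem:flat} with $D=Q^{21}$, at most $2^{-b}p^{hb}$ of the other pairs fail to be $(Q^{-20}b)$-flat. This proves (A2).
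\end{proof}

\subsection{Large degrees}

\begin{proof}[Proof of Proposition~\ref{prop:minor} for large $d$]
Here $q=4$, and we take $\mc{G}$ to be the whole space. Choose a subset of size $b=\lfloor n/4\rfloor$ in each part $P_i$, and let every $S_{ij}$ equal this subset. This is a block system. Let $g$ be the indicator that $\theta(u,w)\le Q^{-100}$.

Apply Lemma~\ref{lem:flat} with $D=Q^{100}$, and put $s=Kb/D$. At most $2^{-b}p^{hb}$ pairs in the support of $g$ are not $s$-flat, which gives (A2). The number of $s$-flat pairs is at most
\[p^{h^2+2h}\big((b+1)p^h\big)^{2s}p^{hb}\le p^{hb}\exp(Q^{-90}b),\]
so (A1) also holds. By Proposition~\ref{prop:global}, it suffices to prove that
\begin{equation}\label{eq:dense}
|\Psi(z)|\le\prod_Bg(z_B)+p^{-2\ell n}.
\end{equation}

Let $G_\rho$ contain each host edge independently with probability $\rho$, chosen so that the expected degree is $d$. Thus $d/n\le\rho\le2/3$. The most likely number of edges of $G_\rho$ is $Nd/2$. By Lemma~\ref{lem:balance}, the regular degree sequence is the most likely one with that number of edges. So $G_\rho$ is $d$-regular with probability at least $e^{-Cn\log n}$, and on this event it is distributed as $G$.

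We detect regularity by integrating over $\alpha\in(\mb{R}/\mb{Z})^N$. Put $y_{uv}=\alpha_u+\alpha_v+\beta(z_u,z_v)/p$ for each host edge. Then
\[|\Psi(z)|\le e^{Cn\log n}\int\prod_{uv}|1-\rho+\rho e(y_{uv})|\,d\alpha\le e^{Cn\log n}\sup_\alpha\exp\Big(-2\rho\sum_{uv}\|y_{uv}\|^2\Big).\]
If $u,u'$ lie in one half of a block $B$ and $v,v'$ lie in the other, then
\[y_{uv}-y_{uv'}-y_{u'v}+y_{u'v'}=\beta(z_u-z_{u'},z_v-z_{v'})/p\pmod 1.\]
By Cauchy--Schwarz, $\sum_{uv}\|y_{uv}\|^2\ge b^2\theta(z_B)/16$. If $g(z_B)=0$ for some $B$, we conclude that
\[|\Psi(z)|\le\exp\big(Cn\log n-ndQ^{-100}/200\big)\le p^{-2\ell n},\]
since $d=Q^{1/\gamma}$. Otherwise \eqref{eq:dense} is trivial.
\end{proof}

\section{Eigenvectors modulo large primes -- Proof of Theorem~\ref{thm:modp}}\label{sec:modp}

\subsection{Initial reduction}
Let $\mc{G}$ be the event of Proposition~\ref{prop:minor}. Let $\mc{X}$ be the set of $X\in\mb{F}_p^{n\times\ell}$ with independent columns and $\one^TX=0$. Then
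\begin{equation}\label{eq:fourier}
N_p(A,\Lambda)=p^{-\ell n}\sum_{X\in\mc{X}}\sum_{\Xi}e_p\big(\on{tr}(\Xi^TAX)-\on{tr}(\Xi^TX\Lambda)\big).
\end{equation}
Let $\Sigma_0(A)$ be the contribution of the degenerate labellings. The second trace in \eqref{eq:fourier} is not random, so Proposition~\ref{prop:minor} gives
\[\mb{E}[1_{\mc{G}}N_p(A,\Lambda)]\le\mb{E}|\Sigma_0(A)|+\Sigma_1+e^{-2\omega},\qquad\Sigma_1=p^{-\ell n}\sum_z|\Psi(z)|,\]
where the last sum is over labellings that are almost degenerate but not degenerate. We will show that $0\le\Sigma_0(A)\le1$ and $\Sigma_1\le e^{-2\omega}$, which proves the theorem.

\subsection{Degenerate labellings}
Let $X\in\mc{X}$. Since $p>n$, the vector $\one$ and the columns $X^{(1)},\dots,X^{(\ell)}$ are linearly independent. Equivalently, the differences of the rows of $X$ span $\mb{F}_p^\ell$. Note also that $\one^T(AX-X\Lambda)=0$.

In the directed case, $(X,\Xi)$ is therefore degenerate exactly when $\Xi=\one a^T$ for some $a\in\mb{F}_p^\ell$. Each such term of \eqref{eq:fourier} has phase zero. Hence $\Sigma_0(A)=p^{-\ell n+\ell}|\mc{X}|\le1$.

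In the undirected case, the differences of a degenerate labelling span a totally isotropic subspace of $E$. This subspace has dimension at most $\ell$ and projects onto the first $\ell$ coordinates, so it is the graph of a skew-symmetric matrix. Thus $(X,\Xi)$ is degenerate exactly when $\Xi=X\Omega+\one a^T$ with $\Omega^T=-\Omega$, and $\Xi$ determines $(\Omega,a)$. Since $X^TAX$ is symmetric, the phase is
\[-\on{tr}(\Omega^TX^TX\Lambda)=\sum_{i<j}\Omega_{ij}(\Lambda_{ii}-\Lambda_{jj})\,X^{(i)}\cdot X^{(j)}.\]
The sum over $(\Omega,a)$ equals $p^{\ell(\ell+1)/2}$ if the columns of $X$ are pairwise orthogonal, and vanishes otherwise. In the first case $X^{(j)}$ is orthogonal to the $j$ independent vectors $\one,X^{(1)},\dots,X^{(j-1)}$. There are at most $\prod_{j\le\ell}p^{n-j}$ such $X$, so again $0\le\Sigma_0(A)\le1$.

\subsection{Almost degenerate labellings}
Fix a polarization, of which there are at most $p^{h^2}$, and a reduction $\bar z$ with a lift $z^0$. The labellings with this reduction are $z^0+w$, where $w$ ranges over the space $\prod_vV_v$ of size $p^{\ell n}$. Since $\beta(V_u,V_v)=0$ for every host edge $uv$,
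\[\Phi_G(z^0+w)=\Phi_G(z^0)+\sum_v\beta\Big(w_v,\sum_{u:\,uv\in G}z^0_u\Big).\]
Let $G'$ be an independent copy of $G$. Expanding the square and averaging over $w$ gives
\[\mb{E}_w|\Psi(z^0+w)|^2\le\kappa(\bar z):=\mb{P}\Big[\sum_{u:\,uv\in G}\bar z_u=\sum_{u:\,uv\in G'}\bar z_u\text{ for all }v\Big].\]
By Cauchy--Schwarz, this reduction contributes at most $\kappa(\bar z)^{1/2}$ to $\Sigma_1$.

On each of $\mc{L}$ and $\mc{R}$, count the vertices outside a largest level set of $\bar z$, and let $s$ be the greater count. If $s=0$, then every lift is degenerate, so we may assume that $s\ge1$. After conditioning on $G'$, Lemma~\ref{lem:single} bounds $\kappa(\bar z)$.

\smallskip\noindent\textbf{The range $s\ge Q^{-2}n$.}
We need only consider reductions that are within $Q^{-6}n$ changes of being constant on each part. Their number is at most
\[p^{2hq}\big((N+1)p^h\big)^{Q^{-6}n}\le\exp(CQ^{-5}n).\]
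Part (a) of the lemma gives $\kappa(\bar z)\le\exp(-cQ^{-2}n)$. So these reductions contribute at most $\exp(-Q^{-3}n)$.

\smallskip\noindent\textbf{The range $1\le s<Q^{-2}n$.}
The number of reductions with a given $s$ is at most $p^{2h}((n+1)p^h)^{2s}\le e^{C\omega s}$. If $d$ is large, then $\min(sd,n)\ge Q^2s$, and part (a) gives $\kappa(\bar z)\le\exp(-cQ\omega s)$. If $d$ is small, then $sd/n\le1/Q=n^{-\gamma}$, and part (b) gives
\[\kappa(\bar z)\le n^{-\gamma sd/5}=\exp(-\gamma d^{1-\gamma/2}\omega s/5).\]
In both cases $\kappa(\bar z)\le e^{-C'\omega s}$, where $C'$ can be made arbitrarily large by increasing $d_0(\ell)$.

Summing over $s$ and over polarizations gives $\Sigma_1\le e^{-2\omega}$. This proves Theorem~\ref{thm:modp}.\qed

\section{Irreducibility -- Proof of Theorem~\ref{thm:main}}\label{sec:irreducible}
This section follows the method of \cite{BV,Eb,FJSS}.

\subsection{Counting roots modulo primes}

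\begin{theorem}[Liu {\cite[Theorem~17.1]{Liu}}]\label{thm:liu}
There is an absolute constant $\vartheta<1$ such that, for every number field $F$, the Dedekind zeta function $\zeta_F(s)$ has no zero with $\on{Re}s>\vartheta$.
\end{theorem}

We may assume that $\vartheta\ge3/4$. Fix a smooth function $\psi\ge0$ supported in $[1,2]$ with integral one. Put $Y=e^\omega/2$ and $\delta=n^{14}Y^{\vartheta-1}$. For a sequence $a_p$ indexed by primes, write
\[\langle a_p\rangle=\frac1Y\sum_p\psi(p/Y)\,a_p\log p.\]
Theorem~\ref{thm:modp} applies to every prime in this average.

\begin{lemma}[Orbits are counted by roots]\label{lem:orbits}
We have $\langle1\rangle=1+O(\delta)$. Let $f\in\mb{Z}[t]$ be monic and squarefree, with degree at most $n$ and all roots of modulus at most $n$. Let $1\le\ell\le6$, and suppose that the Galois group of $f$ has $m$ orbits on ordered $\ell$-tuples of distinct roots. If $r_p$ is the number of ordered $\ell$-tuples of distinct roots of $f$ in $\mb{F}_p$, then $\langle r_p\rangle\ge(1-O(\delta))m$.
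\end{lemma}

\begin{proof}
Let $F$ be a number field of degree $D$ and discriminant $\Delta$, and let $a_p(F)$ be the number of its prime ideals of norm $p$. We first claim that
\begin{equation}\label{eq:pit}
\langle a_p(F)\rangle=1+O\big(Y^{\vartheta-1}(D+\log|\Delta|)\big).
\end{equation}
This is the usual consequence of the explicit formula; see \cite[Chapter~5]{IK}. The sum of the von Mangoldt function of $F$ against $\psi(\on{N}\mathfrak{a}/Y)$ is a Mellin integral of $-\zeta_F'/\zeta_F$. Move the contour to $\on{Re}s=-1/2$. The pole contributes $Y$. The number of zeros crossed with $|\on{Im}s-t|\le1$, and the size of $\zeta_F'/\zeta_F(-1/2+it)$, are both $O(\log|\Delta|+D\log(|t|+2))$. The Mellin transform of $\psi$ decays rapidly, so by Theorem~\ref{thm:liu} the zeros and the new contour contribute $O(Y^\vartheta(D+\log|\Delta|))$. Prime power ideals whose norm is not prime contribute $O(D\sqrt Y\log Y)$. This proves \eqref{eq:pit}, and $F=\mb{Q}$ gives the first assertion.

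For each orbit, let $F$ be the field generated by one of its tuples, so that $D\le n^6$. Some integer combination of the roots in the tuple, with coefficients in $[0,D^2]$, generates $F$. Its conjugates have modulus at most $6D^2n$, so $\log|\Delta|\le D^2\log(12D^2n)\le n^{13}$.

If $p$ does not divide the discriminant of $f$, then $a_p(F)$ is the number of tuples in the orbit fixed by a Frobenius element at $p$. The sum of these numbers over all orbits is $r_p$. The discriminant of $f$ has modulus at most $(2n)^{n^2}$, so its prime divisors contribute $O(n^9/Y)$ to each $\langle a_p(F)\rangle$. Now sum \eqref{eq:pit} over the orbits.
\end{proof}

\subsection{Repeated roots}
Consider the action of $A$ on the sum-zero vectors in $\mb{F}_p^n$. Let $m_p$ be the number of $\lambda\in\mb{F}_p$ that have an eigenspace of dimension at least two or, in the directed case only, a Jordan chain of length two.

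In the first situation $N_p(A,\lambda)\ge p^2-1$. In the second, a chain $(x,x')$ gives $p(p-1)$ chains $(ax,ax'+bx)$ with $a\ne0$. All of them are counted by $N_p(A,\Lambda)$, where $\Lambda$ is the $2\times2$ Jordan block with eigenvalue $\lambda$. Summing Theorem~\ref{thm:modp} over $\lambda$ gives $\mb{E}[1_{\mc{G}}m_p]\le5/p$.

Suppose that $g^2$ divides $\chi_A$ for some monic irreducible $g\in\mb{Z}[t]$. We claim that $m_p$ counts every root of $g$ in $\mb{F}_p$. In the directed case this follows from the Jordan normal form. In the undirected case, let $A'$ be the integer matrix of $A$ on the lattice of sum-zero integer vectors. Since $A'$ is diagonalizable, every minor of $tI-A'$ of order $n-2$ is divisible by $g$. The claim follows on reducing modulo $p$.

Lemma~\ref{lem:orbits}, applied to $g$ with $\ell=1$, now gives $\langle m_p\rangle\ge1/2$. By Markov's inequality, the event $\mc{G}'=\mc{G}\cap\{\chi_A\text{ is squarefree}\}$ satisfies
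\begin{equation}\label{eq:squarefree}
\mb{P}[\mc{G}']\ge1-O(1/Y).
\end{equation}

\subsection{Multiple transitivity}
Let $r_p$ be the number of ordered $6$-tuples of distinct roots of $\chi_A$ in $\mb{F}_p$. If $\Lambda$ is the diagonal matrix of such a tuple, then $N_p(A,\Lambda)\ge(p-1)^6$. By Theorem~\ref{thm:modp},
\[\mb{E}[1_{\mc{G}}r_p]\le\frac{p^6}{(p-1)^6}(1+e^{-\omega})=1+O(1/Y).\]
On $\mc{G}'$, let $m\ge1$ be the number of Galois orbits on ordered $6$-tuples of distinct roots of $\chi_A$. Averaging over $p$ and applying Lemma~\ref{lem:orbits}, we get $\mb{E}[1_{\mc{G}'}m]\le1+O(\delta)$. Together with \eqref{eq:squarefree}, this shows that $\mc{G}'$ holds and $m=1$, except with probability $O(\delta)$.

On that event the Galois group of $\chi_A$ is $6$-transitive on its $n-1$ roots. In particular, $\chi_A$ is irreducible. By the classification of finite simple groups, every finite $6$-transitive permutation group contains the alternating group \cite{Cam}. Finally, \eqref{eq:omega} gives
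\[O(\delta)=O\big(n^{14-(1-\vartheta)d^{\gamma/2}}\big)\le n^{-d^{\gamma/4}}\]
once $d_0$ is large enough. This proves Theorem~\ref{thm:main} with $c=\gamma/4$.\qed

\end{document}
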